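\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vf}{\varphi}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diam}{diam}
\numberwithin{equation}{section}

\begin{document}

\title{The optimal $L_1$-distortion of twisted unions of $L_1$-embeddable metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ostrovskii and Randrianantoanina proved that a twisted union of two $L_1$-embeddable spaces embeds into $L_1$ with bounded distortion under an additional assumption on the two metrics. We determine what happens without it. Fix $K>1$. The largest $L_1$-distortion of a twisted union of two $N$-point spaces of $L_1$-distortion at most $K$ has exact order $\sqrt{\log N/\log\log N}$, and the same is true for arbitrary unions. We also find the optimal dependence on the joining parameter and on the doubling constant. When both spaces embed into $L_1$ isometrically, we obtain the lower bound $\sqrt{\log N}/\log\log N$, which is optimal up to a factor $\sqrt{\log\log N}$.
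\end{abstract}

\section{Introduction}

This paper concerns a quantitative version of the following question.

\begin{question}\label{Q}
A metric space is covered by two subsets, each of which embeds well into a given space. How well does the whole space embed?
\end{question}

Satisfactory answers are known for coarse embeddings into Hilbert space \cite{DG07}, for embeddings into ultrametrics \cite{MN13}, and for bilipschitz embeddings into Hilbert space. To state the last one, write $c_p(X)$ for the infimum of the distortions of embeddings of $X$ into $L_p$-spaces.

\begin{theorem}[K.~Makarychev, Y.~Makarychev \cite{MM16}]\label{T:MM}
If $X=A\cup B$, then $c_2(X)\le 7c_2(A)c_2(B)+2c_2(A)+2c_2(B)$.
\end{theorem}

See \cite{CMMV26} for unions of more than two Euclidean sets. The analogue of Theorem~\ref{T:MM} for $L_1$ was conjectured in \cite{MM16} to be false, and is recorded as open in \cite{KK26}. For two isometric subsets of $L_1$, the best lower bound that we know in the literature is $3$ \cite{OR22}. The upper bound $O(\sqrt{\log|X|})$ follows by applying Theorem~\ref{T:MM} to the square root of the metric and using the work of Chang, Naor and Ren \cite{CNR25}.

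Naor and Rabani \cite[Remark 18]{NR17} suggested looking for a counterexample among twisted unions of hypercubes, a construction used earlier in \cite{JLS86}. The general notion is as follows.

\begin{definition}[\cite{OR22}]
Let $r>0$, and let $d_0,d_1$ be metrics on a finite set $M$ with $|d_0-d_1|\le 2r$. Join $(x,i)$ to $(y,i)$ by an edge of length $d_i(x,y)$, and join $(x,0)$ to $(x,1)$ by an edge of length $r$. The set $M\times\{0,1\}$ with the resulting shortest path metric is the \emph{$r$-twisted union} of $(M,d_0)$ and $(M,d_1)$. Its level $M\times\{i\}$ is isometric to $(M,d_i)$.
\end{definition}

The examples of \cite{NR17} were ruled out by the next result.

\begin{theorem}[Ostrovskii, Randrianantoanina {\cite[Theorem 4.1]{OR22}}]\label{T:OR}
Let $X$ be the $r$-twisted union of $(M,d_0)$ and $(M,d_1)$, where $c_1(M,d_i)\le D_i$. Assume that some $\psi:M\to L_1$ satisfies
\begin{equation}\label{E:min}
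\min\{d_0,d_1\}(x,y)\le\|\psi(x)-\psi(y)\|\le D_2\min\{d_0,d_1\}(x,y)\qquad(x,y\in M).
\end{equation}
Then $c_1(X)$ is bounded in terms of $D_0,D_1,D_2$.
\end{theorem}

\begin{problem}\label{P}
What is the best estimate for $c_1(X)$ if \eqref{E:min} is not assumed?
\end{problem}

For $N\ge16$, $1\le\Phi\le\infty$ and $K\ge1$, let $\tau(N,\Phi,K)$ be the supremum of $c_1(X)$ over all $r$-twisted unions with
\[
|M|\le N,\qquad \diam(M,d_i)\le\Phi r,\qquad c_1(M,d_i)\le K\qquad(i=0,1).
\]
Put $\Lambda(N)=\sqrt{\log N/\log\log N}$. The symbols $\lesssim$, $\gtrsim$ and $\asymp$ hide absolute constants only. Our main result answers Problem~\ref{P}.

\begin{theorem}\label{T:main}
For all $N\ge16$, $1\le\Phi\le\infty$ and $K\ge1$,
\begin{gather*}
\tau(N,\Phi,K)\lesssim K\min\{\Phi,\Lambda(N)\},\\
\tau(N,\Phi,K)\gtrsim\min\Bigg\{\Phi,\ \frac{\Lambda(N)}{\sqrt{\log\big(2+\min\{(K-1)^{-1},\log N\}\big)}}\Bigg\}.
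\end{gather*}
In particular, for each fixed $K>1$ the exact order of $\tau(N,\Phi,K)$ is $\min\{\Phi,\Lambda(N)\}$, and
\[
\tau(N,\Phi,1)\gtrsim\min\Big\{\Phi,\frac{\sqrt{\log N}}{\log\log N}\Big\}.
\]
\end{theorem}

So \eqref{E:min} cannot be omitted from Theorem~\ref{T:OR}, even when $D_0=D_1=1$. The bound $\Lambda(N)$ needs no twisted structure at all. In the next statement, the \emph{doubling constant} of $A$ is the least $\lambda\ge2$ such that every bounded subset of $A$ is a union of $\lambda$ sets of at most half its diameter.

\begin{theorem}\label{T:union}
Let $X=A\cup B$ be a metric space.
\begin{enumerate}
\item[\rm(a)] If $|A|\le N$, where $N\ge16$, then $c_1(X)\lesssim(c_1(A)+c_1(B))\,\Lambda(N)$.
\item[\rm(b)] If the doubling constant of $A$ is at most $\lambda$, then $c_1(X)\lesssim(c_1(A)+c_1(B))\sqrt{\log\lambda}$.
\end{enumerate}
Both orders of growth are attained by twisted unions with $c_1(A),c_1(B)\le2$.
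\end{theorem}

No restriction is placed on the size of $B$. Theorem~\ref{T:union} applies in particular to the generalized twisted unions of \cite{OR22}, without the additional hypotheses of \cite[Section 5]{OR22}. Together, the two theorems show that for fixed $K>1$ twisted unions with a constant joining parameter are, up to a constant, the worst of all unions.

Two matters are left open. For $K=1$ our estimates match when $\Phi\le\sqrt{\log N}/\log\log N$, but for larger $\Phi$ they may differ by a factor of up to $\sqrt{\log\log N}$. Also, we do not determine the growth of $\tau$ as $K\to\infty$.

The examples are built in Section~\ref{S:ex}. Their two metrics count separating hyperplanes in two independent random arrangements. At large scales both are nearly Euclidean, while at small scales they favour different sets of directions. The upper bounds are proved in Section~\ref{S:up}. In Section~\ref{S:low} we show that no cut can be cheap for both arrangements, which gives the lower bounds.

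\section{Preliminary facts and notation}

We write $|x|$ for the Euclidean norm and $\|\cdot\|_1$ for the norm of $\ell_1$ or $L_1$.

The number $c_1(X)$ is the supremum of $c_1$ over the finite subsets of $X$. Every finite subset of $L_1$ is isometric to a set of $\{0,1\}$-valued functions in $L_1(\Omega,\mu)$, for some finite set $\Omega$ and some measure $\mu$; see \cite{DL97,Ost13}. We call a map whose values are such functions \emph{binary}.

Let $g_1,g_2,\dots$ be independent standard Gaussian vectors in $\R^m$. Symmetrization and the contraction principle \cite{LT91} give
\begin{equation}\label{E:emp}
\E\sup_{|x|=1}\Big|\frac1n\sum_{j=1}^n|\langle g_j,x\rangle|-\sqrt{\frac2\pi}\Big|\le4\sqrt{\frac mn}.
\end{equation}
For $s\le m$, all singular values of the matrix with columns $g_1,\dots,g_s$ lie in
\begin{equation}\label{E:sv}
[\sqrt m-\sqrt s-t,\ \sqrt m+\sqrt s+t]
\end{equation}
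with probability at least $1-2e^{-t^2/2}$ \cite[Theorem II.13]{DS01}.

Let $\gamma$ be the standard Gaussian measure on $\R^m$ and $\vf$ its density. The Ornstein--Uhlenbeck semigroup is $T_tu(x)=\int u(y)k_t(x,y)\,dy$, where $k_t(x,\cdot)$ is the Gaussian density with mean $e^{-t}x$ and covariance $(1-e^{-2t})I$. We have
\begin{equation}\label{E:ker}
\nabla_xk_t=-e^{-t}\nabla_yk_t,\qquad \int k_t(x,y)\,d\gamma(x)=\vf(y).
\end{equation}
For bounded measurable $u$ (see \cite{BGL14}),
\begin{equation}\label{E:OU}
\Var_\gamma u=2\int_0^\infty\!\!\int|\nabla T_tu|^2\,d\gamma\,dt,\qquad |\nabla T_tu|\le\frac{\|u\|_\infty}{\sqrt{2t}}.
\end{equation}

For a map $F$ between normed spaces, put $\lip F(x)=\limsup_{y\to x}\|F(y)-F(x)\|/\|y-x\|$. If $F$ is continuous and $\lip F\le L$ outside a finite set, then $F$ is $L$-Lipschitz, as one sees by restricting it to segments.

\section{Twisted unions of hyperplane arrangements}\label{S:ex}

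In this section and in Section~\ref{S:low}, $m$ is an integer exceeding a sufficiently large absolute constant, and
\[
1\le K\le2,\qquad \eta=\max\Big\{\frac{K-1}3,\frac1m\Big\},\qquad n=\Big\lceil\frac{1000m}{\eta^2}\Big\rceil,\qquad \frac7m\le r\le14.
\]
We normalize the Euclidean norm on $\R^m$ by setting $\|x\|=\sqrt{2/(\pi m)}\,|x|$.

The first lemma is a form of the theorem of Kashin \cite{Kas77} and Garnaev and Gluskin \cite{GG84}. Part (c) is proved by the block argument of \cite{CRT06}.

\begin{lemma}\label{L:frames}
There are vectors $\theta^i_j\in\R^m$ $(i=0,1;\ 1\le j\le n)$ and a positive number $\ep\lesssim\sqrt{\log(1/\eta)/m}$ with the following properties.
\begin{enumerate}
\item[\rm(a)] No two of the vectors are parallel, and $\frac12\le|\theta^i_j|\le\frac32$.
\item[\rm(b)] $\big|\frac1n\sum_j|\langle\theta^i_j,x\rangle|-\|x\|\big|\le\eta\|x\|$ for all $x\in\R^m$ and $i=0,1$.
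\item[\rm(c)] If $b=(b^i_j)\in\R^{2n}$ and $v_i=\sum_jb^i_j\theta^i_j$, then $|v_0|\le3|v_0-v_1|+\ep\|b\|_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take independent standard Gaussian vectors divided by $\sqrt m$. By \eqref{E:emp} and Markov's inequality, (b) fails for a given $i$ with probability less than $1/4$.

Let $\Theta$ be the $m\times2n$ matrix with columns $\theta^0_j$ and $-\theta^1_j$. Put $s=\lfloor cm/\log(1/\eta)\rfloor$. Since $1\le\log(1/\eta)\le\log m$, we can choose the absolute constant $c>0$ so small that, for large $m$,
\[
2\le s\le m/16,\qquad \binom{2n}s\le\Big(\frac{2en}s\Big)^s\le e^{m/64}.
\]
Apply \eqref{E:sv} with $t=\sqrt m/4$ to every set of $s$ columns. With probability at least $1-2e^{-m/64}$ we get
\begin{equation}\label{E:rip}
\tfrac12|z|\le|\Theta z|\le\tfrac32|z|\quad\text{whenever $z$ has at most $s$ nonzero coordinates.}
\end{equation}
Fix vectors for which both (b) and \eqref{E:rip} hold. Then (a) holds as well.

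For (c), write $b=z_1+z_2+\cdots$, where $z_1$ contains the $s$ coordinates of $b$ of largest modulus, $z_2$ contains the next $s$, and so on. As $|z_{l+1}|\le\|z_l\|_1/\sqrt s$, we have $\sum_{l\ge2}|z_l|\le\zeta:=\|b\|_1/\sqrt s$. Since $\Theta b=v_0-v_1$, \eqref{E:rip} gives $|z_1|\le2|v_0-v_1|+3\zeta$. Now apply \eqref{E:rip} to the restriction of each $z_l$ to the coordinates with $i=0$. This yields
\[
|v_0|\le\tfrac32(|z_1|+\zeta)\le3|v_0-v_1|+6\zeta,
\]
so we may take $\ep=6/\sqrt s$.
\end{proof}

\begin{example}\label{Ex}
The \emph{$i$-walls} are the hyperplanes $\{x:m\langle\theta^i_j,x\rangle=k\}$, where $1\le j\le n$ and $k\in\mathbb Z$. The components of the complement of the $i$-walls are the \emph{$i$-cells}. The components of the complement of all walls are the \emph{joint cells}.

Let $Q=\{x:|x|<3\sqrt m\}$. Form $M\subset Q$ by choosing one point from each joint cell that meets $Q$. (As we recall, rounding Gaussian linear forms to obtain a small finite space is also an ingredient of the Sparsest Cut examples in \cite{Ope26b}.) Define
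\[
\rho_i(x,y)=\frac1{mn}\sum_{j=1}^n\big|\lfloor m\langle\theta^i_j,x\rangle\rfloor-\lfloor m\langle\theta^i_j,y\rangle\rfloor\big|,\qquad
\sigma_i=\rho_i+\frac{\rho_{1-i}}{7mn}.
\]
Thus $mn\rho_i$ counts separating $i$-walls. The small second term makes $\sigma_i$ a metric on $M$, and $(M,\sigma_i)$ is isometric to a subset of $\ell_1^{2n}$.

Consider the graph on $X=M\times\{0,1\}$ in which $(x,i)$ and $(y,i)$ are joined by an edge of length $K\sigma_i(x,y)$, and $(x,0)$ and $(x,1)$ by an edge of length $r$. Let $d$ be its shortest path metric, and let $d_i(x,y)=d((x,i),(y,i))$.
\end{example}

For $x,y\in Q$ we have $\|x-y\|<5$. By Lemma~\ref{L:frames}(b),
\begin{equation}\label{E:rho}
\big|\rho_i(x,y)-\|x-y\|\big|\le\eta\|x-y\|+\frac1m.
\end{equation}
It follows that on $Q\times Q$
\begin{equation}\label{E:sigma}
\rho_i\le\sigma_i\le\rho_i+\frac1{mn}\le7.
\end{equation}

\begin{lemma}\label{L:ex}
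The space $(X,d)$ is the $r$-twisted union of $(M,d_0)$ and $(M,d_1)$. Moreover,
\[
\sigma_i\le d_i\le K\sigma_i,\qquad \diam(M,d_i)\le14,\qquad |M|\le m^{5m}.
\]
In particular, $c_1(M,d_i)\le K$.
\end{lemma}

\begin{proof}
We first check that
\begin{equation}\label{E:exc}
\sigma_i\le K\sigma_{1-i}+2r.
\end{equation}
By \eqref{E:rho} and \eqref{E:sigma}, $\sigma_i(x,y)$ differs from $\|x-y\|$ by at most $\eta\|x-y\|+2/m$. If $\eta=1/m$, this gives $|\sigma_0-\sigma_1|\le14/m\le2r$. If $\eta=(K-1)/3$, then $(1+\eta)/(1-\eta)\le K\le2$, and so
\[
\sigma_i\le K(\sigma_{1-i}+2/m)+2/m\le K\sigma_{1-i}+2r.
\]

A path with both ends in level $i$ consists of edges within that level and of excursions to the other level. By \eqref{E:exc}, an excursion from $(x,i)$ to $(y,i)$ has length at least $\sigma_i(x,y)$. Hence $\sigma_i\le d_i\le K\sigma_i\le14$.

The triangle inequality gives $|d_0-d_1|\le2r$. Replacing the length of each edge by the $d$-distance between its ends does not change $d$. So $(X,d)$ is the twisted union.

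The number $h$ of walls meeting $Q$ is at most $2n\cdot10m^{3/2}$. This is less than $m^5$, because $n\le1001m^3$. These walls cut $Q$ into at most $\sum_{l\le m}\binom hl\le(h+1)^m\le m^{5m}$ pieces.
\end{proof}

\section{On $L_1$-embeddability of unions and twisted unions}\label{S:up}

As in \cite{MM16}, we embed a union by extending the embeddings of its two parts. We first prove the extension estimate needed for this.

The proof combines three earlier ideas. Johnson and Lindenstrauss \cite{JL84} extended Hilbert-valued maps by extending a Gaussian process and then projecting. Lee and Naor \cite{LN05} gained a factor $\log\log N$ by averaging over a range of scales. The return from $L_2$ to $L_1$ through a coordinatewise map is Naor's de-H\"oldering \cite{Nao26}. As we recall, the cubic that we use for this last step is the one used in \cite{Ope26a}.

\begin{lemma}\label{L:scale}
Let $E$ be a finite subset of a normed space $(V,\|\cdot\|)$, and let $\phi:E\to L_1(\Omega,\mu)$ be binary and $1$-Lipschitz. Let $t>0$ and $\emptyset\ne E_t\subset E$. Put
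\[
w_t(x)=\log\sum_{a\in E_t}e^{-t\|x-a\|}-\log\sum_{a\in E_t}e^{-3t\|x-a\|}.
\]
There is a Lipschitz map $F_t:V\to L_1(\Omega,\mu)$ such that, for all $x\in V$ and $b\in E$,
\begin{equation}\label{E:scale}
\lip F_t(x)\le13\sqrt{w_t(x)},\qquad \|F_t(x)-\phi(b)\|_1\le\frac32\Big(\frac{w_t(x)}t+\|x-b\|\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $g$ be a standard Gaussian vector in the finite-dimensional space $L_2(\Omega,\mu)$. In this proof $a$ ranges over $E_t$. Define
\[
Z(x,g)=\sum_ae^{\sqrt t\langle g,\phi(a)\rangle-3t\|x-a\|},\qquad
p_a(x,g)=\frac{e^{\sqrt t\langle g,\phi(a)\rangle-3t\|x-a\|}}{Z(x,g)},
\]
and $H(x)=\E\sum_ap_a(x,g)\phi(a)$. Each $H(x)$ is a $[0,1]$-valued function on $\Omega$. Gaussian integration by parts gives
\[
H(x)=t^{-1/2}\,\E\,\nabla_g\log Z(x,g)=t^{-1/2}\,\E\,[g\log Z(x,g)].
\]
For every $g$, the function $\log Z(\cdot,g)$ is $3t$-Lipschitz. Testing against unit vectors of $L_2$, we obtain
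\begin{equation}\label{E:H}
\|H(x)-H(y)\|_2\le3\sqrt t\,\|x-y\|.
\end{equation}

Fix $x$ and let $\varrho=\E\sum_ap_a\|x-a\|$. We claim that $t\varrho\le w_t(x)$. Let $a_0$ be a point of $E_t$ nearest to $x$, and set $G_a=\langle g,\phi(a)-\phi(a_0)\rangle$. Since $\phi$ is binary,
\[
\E G_a^2=\|\phi(a)-\phi(a_0)\|_1\le\|a-a_0\|\le2\|x-a\|.
\]
By Jensen's inequality,
\[
t\sum_ap_a\|x-a\|\le\log\sum_ap_ae^{t\|x-a\|}
=\log\sum_ae^{\sqrt tG_a-2t\|x-a\|}-\log\sum_ae^{\sqrt tG_a-3t\|x-a\|}.
\]
The first logarithm on the right has expectation at most $\log\sum_ae^{-t\|x-a\|}$, because $\E e^{\sqrt tG_a}\le e^{t\|x-a\|}$. The second is a convex function of the centered vector $(G_a)$, so its expectation is at least $\log\sum_ae^{-3t\|x-a\|}$. This proves the claim.

Since $\phi$ is $1$-Lipschitz and $\|x-a_0\|\le\varrho$, we also have
\begin{equation}\label{E:Hb}
\|H(x)-\phi(b)\|_1\le\varrho+\|x-b\|\quad(b\in E),\qquad \|H(x)-\phi(a_0)\|_1\le2\varrho.
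\end{equation}

Let $S(v)=3v^2-2v^3$, and define $F_t(x)=S(H(x))$ pointwise on $\Omega$. The function $S$ fixes $0$ and $1$ and is $\frac32$-Lipschitz on $[0,1]$. So \eqref{E:Hb} gives the second inequality in \eqref{E:scale}.

On $[0,1]$ we have $S'(v)^2=36v^2(1-v)^2\le9\min\{v,1-v\}$. Therefore
\[
\|S'(H(x))\|_2^2\le9\|H(x)-\phi(a_0)\|_1\le18\varrho.
\]
By the Cauchy--Schwarz inequality and \eqref{E:H}, $\lip F_t(x)\le\sqrt{18\varrho}\cdot3\sqrt t\le13\sqrt{w_t(x)}$.
\end{proof}

\begin{proposition}\label{P:ext}
Let $E$ be a nonempty subset of a finite metric space $X$. Every binary Lipschitz map $\phi:E\to L_1(\Omega,\mu)$ has an extension $X\to L_1(\Omega,\mu)$ whose Lipschitz constant is at most $L$ times that of $\phi$. Here one can take $L\lesssim\Lambda(N)$ if $|E|\le N$ and $N\ge16$, and $L\lesssim\sqrt{\log\lambda}$ if the doubling constant of $E$ is at most $\lambda$.
\end{proposition}

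\begin{proof}
Embed $X$ isometrically into a normed space $V$, and rescale $\mu$ so that $\phi$ is $1$-Lipschitz. Let $u(x)$ be the distance from $x\in V$ to $E$.

Below we choose numbers $0<\alpha<\beta$ and sets $E_t\subset E$ which change only finitely many times as $t$ varies. Writing $I(x)=[\alpha/u(x),\beta/u(x)]$ and $J=\log(\beta/\alpha)$, we will have, for $x\notin E$,
\begin{equation}\label{E:two}
w_t(x)\le w^*\ \text{ whenever }tu(x)\le2\beta,\qquad \frac1J\int_{I(x)}w_t(x)\frac{dt}t\le\bar w,
\end{equation}
with suitable constants $w^*$ and $\bar w$. Using the maps constructed in Lemma~\ref{L:scale}, put $F=\phi$ on $E$ and
\[
F(x)=\frac1J\int_{I(x)}F_t(x)\frac{dt}t\qquad(x\notin E).
\]

Let $x\notin E$, and let $b\in E$ be nearest to $x$. By \eqref{E:scale}, $\|F(x)-\phi(b)\|_1\le\frac32(w^*/\alpha+1)u(x)$. Hence $F$ is continuous at the points of $E$.

Both $I(x)$ and $I(y)$ have $dt/t$-measure $J$. So, for $y$ near $x$,
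\[
J\big(F(y)-F(x)\big)=\int_{I(x)}\big(F_t(y)-F_t(x)\big)\frac{dt}t+\int\big(\mathbf 1_{I(y)}-\mathbf 1_{I(x)}\big)\big(F_t(y)-\phi(b)\big)\frac{dt}t.
\]
Let $y\to x$. The symmetric difference of $I(x)$ and $I(y)$ has measure at most $(2+o(1))\|x-y\|/u(x)$. On this set, \eqref{E:scale} and \eqref{E:two} give
\[
\|F_t(y)-\phi(b)\|_1\le\big(\tfrac32+o(1)\big)(w^*/\alpha+1)u(x).
\]
The maps $F_t$, $t\in I(x)$, are uniformly Lipschitz by \eqref{E:H}, so Fatou's lemma applies to the first integral. With the Cauchy--Schwarz inequality we get
\begin{equation}\label{E:L}
\lip F(x)\le13\sqrt{\bar w}+\frac3J\Big(\frac{w^*}\alpha+1\Big).
\end{equation}
The right-hand side is therefore a Lipschitz constant for $F$. It remains to choose the parameters.

\emph{The case $|E|\le N$.} Let $\ell=\log N$, $\alpha=\sqrt\ell$, $\beta=\ell$ and $E_t=E$. Fix $x\notin E$ and write $u=u(x)$. The function $W(t)=\log\sum_{a\in E}e^{-t\|x-a\|}$ satisfies
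\[
-tu\le W(t)\le\ell-tu.
\]
Since $w_t(x)=W(t)-W(3t)$, we may take $w^*=5\ell$. Moreover,
\[
\int_{I(x)}w_t(x)\frac{dt}t=\int_{\alpha/u}^{3\alpha/u}W(t)\frac{dt}t-\int_{\beta/u}^{3\beta/u}W(t)\frac{dt}t\le4\ell\log3.
\]
As $J=\frac12\log\ell$, we may take $\bar w\lesssim\ell/\log\ell$. Then \eqref{E:L} gives $L\lesssim\Lambda(N)$.

\emph{The doubling case.} Let $k=\log_2\lambda\ge1$, $\alpha=k/2$ and $\beta=k$. Let $E_t$ be a maximal subset of $E$ with mutual distances greater than $k/t$, chosen greedily in a fixed order.

If $tu(x)\le2k$, some point of $E_t$ is within $3k/t$ of $x$. Hence $\sum_{a\in E_t}e^{-3t\|x-a\|}\ge e^{-9k}$. For each integer $l\ge1$, at most $\lambda^{\lceil\log_2(2l)\rceil}\le(4l)^k$ points of $E_t$ are within $lk/t$ of $x$. Hence
\[
\sum_{a\in E_t}e^{-t\|x-a\|}\le\sum_{l\ge1}(4le^{1-l})^k\le11^k.
\]
Thus \eqref{E:two} holds with $w^*=\bar w=12k$, and \eqref{E:L} gives $L\lesssim\sqrt k$.
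\end{proof}

\begin{proof}[Proof of the estimates in Theorem~\ref{T:union}]
We may assume that $X$ is finite and that $A,B$ are nonempty. Take binary noncontracting embeddings $\phi_A$ and $\phi_B$ of $A$ and $B$, with Lipschitz constants $D_A\le2c_1(A)$ and $D_B\le2c_1(B)$. Let $L\ge1$ be the bound of Proposition~\ref{P:ext}, which applies to every subset of $A$. Extend $\phi_A$ to an $LD_A$-Lipschitz map $F_A$ on $X$.

To extend $\phi_B$ we use a covering argument of the kind in \cite{MM16}. For $a\in A$, let $\pi(a)\in B$ be a nearest point and put $u(a)=d(a,B)$. Go through $A$ in order of nondecreasing $u$, keeping a point $a$ unless some previously kept $a'$ satisfies $d(a,a')\le u(a)$.

The distance between two kept points exceeds both of their values of $u$. So $\pi$ is $3$-Lipschitz on the set of kept points. Extend $\phi_B\circ\pi$ from this set to a $3LD_B$-Lipschitz map $\psi$ on $A$.

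Each $a\in A$ has a kept point $a'$ with $d(a,a')\le u(a)$ and $u(a')\le u(a)$. Thus, for $b\in B$,
\[
\|\psi(a)-\phi_B(b)\|_1\le3LD_B\,u(a)+D_B\,d(\pi(a'),b)\le6LD_B\,d(a,b).
\]
Consequently $\psi$ and $\phi_B$ together define a $6LD_B$-Lipschitz map $F_B$ on $X$.

Now map $X$ into $L_1\oplus_1L_1\oplus_1\R$ by
\[
G(x)=\big(F_A(x),\,F_B(x),\,(6LD_B+1)\,d(x,B)\big).
\]
The Lipschitz constant of $G$ is at most $LD_A+12LD_B+1$, and $G$ contracts no distance within $A$ or within $B$. For $a\in A$ and $b\in B$,
\[
\|F_B(a)-F_B(b)\|_1\ge d(\pi(a),b)-6LD_B\,u(a)\ge d(a,b)-(6LD_B+1)u(a).
\]
Adding the last coordinate gives $\|G(a)-G(b)\|_1\ge d(a,b)$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{T:main}]
Theorem~\ref{T:union}(a) gives $\tau(N,\Phi,K)\lesssim K\Lambda(N)$. For $\Phi<\infty$ we use a simplified form of the embedding in \cite{OR22}. Fix $x_0\in M$ and noncontracting $2K$-Lipschitz maps $\phi_i:(M,d_i)\to L_1$. Put
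\[
G(x,0)=(\phi_0(x),\phi_1(x_0),(1+\Phi)r),\qquad G(x,1)=(\phi_0(x_0),\phi_1(x),0).
\]
On each level, $G$ is noncontracting and $2K$-Lipschitz. Distances between points of different levels lie in $[r,(1+\Phi)r]$. The distances between their images lie in $[(1+\Phi)r,(1+\Phi+4K\Phi)r]$. So the distortion is at most $6K\Phi$.
\end{proof}

\section{Lower bound on distortion}\label{S:low}

We return to the notation of Section~\ref{S:ex}. Suppose that $u:\R^m\to\{0,1\}$ is constant on $i$-cells. Its jump $[u]$ across an $i$-wall, taken in the direction of the corresponding $\theta^i_j$, is defined almost everywhere on that wall. The Gaussian perimeter of $u$ is
\[
P(u)=\sum_H\int_H|[u]|\,\vf\,dS,
\]
where $H$ runs over the $i$-walls and $dS$ is the $(m-1)$-dimensional surface measure.

The Gaussian isoperimetric inequality gives only $\Var_\gamma u\lesssim P(u)$. The next lemma gains the factor $\ep$ when $u$ is close to a function built from the other arrangement. Its proof is in the spirit of Ledoux's semigroup method \cite{Led94}.

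\begin{lemma}\label{L:cut}
For $i=0,1$, let $u_i:\R^m\to\{0,1\}$ be constant on $i$-cells. Then
\[
\Var_\gamma u_0\le9\int|u_0-u_1|\,d\gamma+11\ep\big(P(u_0)+P(u_1)\big).
\]
\end{lemma}

\begin{proof}
Fix $t>0$ and put $v_i=\nabla T_tu_i$. By \eqref{E:ker} and the divergence theorem on each cell,
\[
v_i(x)=\sum_jb^i_j(x)\theta^i_j,\qquad b^i_j(x)=\frac{e^{-t}}{|\theta^i_j|}\sum_{H\perp\theta^i_j}\int_H[u_i](y)\,k_t(x,y)\,dS(y).
\]
The series converge absolutely, since parallel walls are equally spaced and $k_t(x,\cdot)$ is a Gaussian density. By Lemma~\ref{L:frames}(a) and the second identity in \eqref{E:ker},
\begin{equation}\label{E:b}
\int\|b(x)\|_1\,d\gamma(x)\le2e^{-t}\big(P(u_0)+P(u_1)\big).
\end{equation}

Multiply the inequality of Lemma~\ref{L:frames}(c) by $|v_0|$, and use $3|v_0||v_0-v_1|\le\frac12|v_0|^2+\frac92|v_0-v_1|^2$. Together with the gradient bound in \eqref{E:OU}, this gives, at every point,
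\[
|v_0|^2\le9|v_0-v_1|^2+2\ep|v_0|\,\|b\|_1\le9|v_0-v_1|^2+\frac{2\ep}{\sqrt{2t}}\|b\|_1.
\]
Integrate with respect to $2\,d\gamma\,dt$. By \eqref{E:OU} and \eqref{E:b},
\[
\Var_\gamma u_0\le9\Var_\gamma(u_0-u_1)+8\ep\big(P(u_0)+P(u_1)\big)\int_0^\infty\frac{e^{-t}}{\sqrt{2t}}\,dt.
\]
The last integral equals $\sqrt{\pi/2}<11/8$. Finally, $(u_0-u_1)^2=|u_0-u_1|$.
\end{proof}

\begin{theorem}\label{T:low}
The twisted union of Example~\ref{Ex} satisfies
\[
c_1(X)\gtrsim\min\Big\{\frac1r,\ \sqrt{\frac m{\log(1/\eta)}}\Big\}.
\]
\end{theorem}

\begin{proof}
Let $f:X\to L_1(\Omega,\mu)$ be binary, noncontracting and $D$-Lipschitz. In each $i$-cell that meets $Q$, choose one point of $M$. To all other $i$-cells assign a fixed point of $M$. Let $p_i(x)$ be the point assigned to the $i$-cell of $x$, and put
\[
F_i(x)=f(p_i(x),i),\qquad u_i^\omega(x)=F_i(x)(\omega).
\]
Points on walls form a null set and are ignored. We apply Lemma~\ref{L:cut} to $u_0^\omega,u_1^\omega$ and integrate over $\omega$. Three terms have to be estimated. To control what happens outside $Q$ we use
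\begin{equation}\label{E:tail}
\mathbf 1_{\R^m\setminus Q}(y)\le e^{|y|^2/4-9m/4},
\end{equation}
which implies $\gamma(\R^m\setminus Q)\le2^{m/2}e^{-9m/4}\le e^{-m}$.

\emph{The variance.} Suppose that $x,y\in Q$ and $|x-y|\ge\sqrt m$. By Lemma~\ref{L:ex} and \eqref{E:rho},
\[
\|F_0(x)-F_0(y)\|_1\ge\rho_0(x,y)\ge\frac23\sqrt{\frac2\pi}-\frac1m\ge\frac12.
\]
For large $m$ such pairs have $(\gamma\times\gamma)$-measure at least $1/2$. Therefore
\begin{equation}\label{E:1}
\int\Var_\gamma u_0^\omega\,d\mu=\frac12\iint\|F_0(x)-F_0(y)\|_1\,d\gamma(x)\,d\gamma(y)\ge\frac18.
\end{equation}

\emph{The difference between the levels.} Let $x\in Q$, and let $z\in M$ lie in the joint cell of $x$. Then $\rho_i(p_i(x),z)=0$, so $d_i(p_i(x),z)\le2/(mn)$ by \eqref{E:sigma}. Hence $\|F_0(x)-F_1(x)\|_1\le D(r+4/(mn))$. Outside $Q$ we use $\diam X\le28$. Since $r\ge7/m$,
\begin{equation}\label{E:2}
\iint|u_0^\omega-u_1^\omega|\,d\gamma\,d\mu\le D\Big(r+\frac4{mn}+28e^{-m}\Big)\le2Dr.
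\end{equation}

\emph{The perimeters.} Consider a point of $Q$ that lies on exactly one $i$-wall. Both adjacent $i$-cells meet $Q$, and their chosen points are at $\rho_i$-distance $1/(mn)$. By \eqref{E:sigma}, their $d_i$-distance is at most $4/(mn)$. So the jump of $F_i$ at this point has norm at most $4D/(mn)$. Outside $Q$, jumps have norm at most $14D$.

For fixed $i$ and $j$, the walls $H_k$ orthogonal to $\theta^i_j$ are at signed distances $kh$ from the origin, where $k\in\mathbb Z$ and $h=1/(m|\theta^i_j|)\ge2/(3m)$. Thus
\[
\sum_k\int_{H_k}\vf\,dS=\sum_k\frac{e^{-k^2h^2/2}}{\sqrt{2\pi}}\le1+\frac1h\le2m,
\]
and, by \eqref{E:tail},
\[
\sum_k\int_{H_k\setminus Q}\vf\,dS\le e^{-9m/4}\,2^{(m-1)/2}\sum_k\frac{e^{-k^2h^2/4}}{\sqrt{2\pi}}\le2me^{-m}.
\]
Summing over the $n\le1001m^3$ directions, we obtain
\begin{equation}\label{E:3}
\int P(u_i^\omega)\,d\mu\le n\Big(\frac{4D}{mn}\cdot2m+14D\cdot2me^{-m}\Big)\le9D.
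\end{equation}

Lemma~\ref{L:cut} and \eqref{E:1}--\eqref{E:3} yield
\[
\frac18\le18Dr+198D\ep.
\]
Since $\ep\lesssim\sqrt{\log(1/\eta)/m}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{T:main}]
Since $\tau\ge1$, we may assume that $N$ is large. Let $m$ be the largest integer with $m^{5m}\le N$. Then $m\asymp\Lambda(N)^2$ and $m\le\log N$.

Use Example~\ref{Ex} with $\min\{K,2\}$ in place of $K$ and with $r=\max\{7/m,14/\Phi\}$. By Lemma~\ref{L:ex}, this twisted union is among those that define $\tau(N,\Phi,K)$. Furthermore,
\[
\log(1/\eta)\lesssim\log\big(2+\min\{(K-1)^{-1},\log N\}\big),\qquad \frac1r\gtrsim\min\{\Phi,m\}.
\]
The required bound now follows from Theorem~\ref{T:low}.
\end{proof}

\begin{proof}[Proof of the optimality assertion in Theorem~\ref{T:union}]
For (a), use Theorem~\ref{T:main} with $K=2$ and $\Phi=\infty$.

For (b), take $K=2$ and $r=7/m$ in Example~\ref{Ex}. Then $\eta=1/3$ and $n=9000m$. Both levels embed into $\ell_1^{2n}$ with distortion at most $2$, so their doubling constants are $e^{O(m)}$. On the other hand, $c_1(X)\gtrsim\sqrt m$ by Theorem~\ref{T:low}.
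\end{proof}

\end{document}
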